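\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\prob}{\mathbb P}
\newcommand{\expect}{\mathbb E}
\newcommand{\eps}{\epsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\scl}{scl}

\begin{document}

\title{Generic commutator length in hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The commutator length of a group element is the least genus of a surface that it bounds. Let $G$ be a non-elementary hyperbolic group with exponential growth rate $h$. We show that almost every element of length at most $n$ in $[G,G]$ has commutator length $(\frac14+o(1))hn/\log n$. Only the order of magnitude was known, even for free groups. More generally, the number of elements of length at most $n$ and commutator length at most $k$ is $\exp(\min\{hn,\ hn/2+2k\log n\}+o(n))$, uniformly in $k\ge1$. In a free group it follows that commutator length is typically $3/2$ times stable commutator length.

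The lower bound on commutator length comes from counting triangulated surfaces, and the upper bound from counting pairs of them.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the genus of a typical loop. If $g$ lies in the commutator subgroup of a group $G$, its \emph{commutator length} $\cl(g)$ is the least number of commutators with product $g$. Equivalently, it is the least genus of an oriented surface in a $K(G,1)$ whose boundary is the loop $g$. How large is $\cl(g)$ for a typical element of length $n$ in a free group, or in a hyperbolic group? We answer this up to a factor $1+o(1)$.

We begin with what is known. The stable commutator length $\scl(g)=\lim\cl(g^j)/j$ is the better understood quantity. Calegari and Walker \cite{CW} proved that a random word of length $n$ in the commutator subgroup of a free group of rank $r\ge2$ has
\begin{equation}\label{eq:CW}
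\scl(g)=\Big(\frac16+o(1)\Big)\frac{hn}{\log n},\qquad h=\log(2r-1).
\end{equation}
For word metrics on hyperbolic groups, Calegari and Maher \cite{CM} showed that both $\scl(g)$ and $\cl(g)$ typically lie between two constant multiples of $n/\log n$. These results leave open whether $\cl(g)\log n/n$ converges, and whether $\cl$ and $\scl$ are asymptotically equal, even in the free group of rank two. At the other extreme, elements of fixed commutator length are counted in \cite{Park,ES,CCN}.

Throughout, $G$ is a non-elementary hyperbolic group acting properly and cocompactly by isometries on a proper geodesic space $X$ with base point $o$. For example, $X$ may be any Cayley graph of $G$, or the universal cover of a closed negatively curved manifold. Torsion is allowed. Put $|g|=d(o,go)$ and $B(n)=\{g:|g|\le n\}$, and let $h=\lim\frac1n\log|B(n)|$. Let $N(n,k)$ be the number of $g\in B(n)\cap[G,G]$ with $\cl(g)\le k$.

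\medskip
\noindent{\bf Theorem \ref{thm:few}.}
{\it Uniformly in $k\ge1$, we have $\log N(n,k)\le hn/2+2k\log n+o(n)$.}
\medskip

So a typical element needs at least about $hn/(4\log n)$ commutators. Our main result says that this many suffice.

\medskip
\noindent{\bf Theorem \ref{thm:main}.}
{\it For every $\eps>0$ there is $c>0$ such that, for large $n$, all but at most $e^{hn-n^c}$ elements $g\in B(n)\cap[G,G]$ satisfy
$$\Big|\cl(g)\,\frac{\log n}{n}-\frac h4\Big|\le\eps.$$}

The set $B(n)\cap[G,G]$ has at least $e^{hn}n^{-C}$ elements, so the exceptions are a vanishing fraction of it. Comparison with \eqref{eq:CW} shows that in a free group $\cl(g)/\scl(g)\to3/2$ in probability. We also find that Theorem \ref{thm:few} is sharp until it exceeds the size of the ball.

\medskip
\noindent{\bf Theorem \ref{thm:growth}.}
{\it Uniformly in $k\ge1$,
$$\log N(n,k)=\min\{hn,\ hn/2+2k\log n\}+o(n).$$}

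The starting point is an idea of Dotterrer, Guth and Kahle \cite{DGK}. To rule out small $2$-cycles in a random complex, they resolve each cycle into a triangulated surface and count the surfaces. There are about $f^{f/2}$ shapes with $f$ triangles. If each triangle is available with probability $p$, this factor cannot make up for $p^f$ until $f$ is about $p^{-2}$.

In our problem, a surface of genus $k$ is glued from $f=4k-2$ triangles, so it has about $k^{2k}$ shapes. A shape pairs up the pieces of the boundary word, so that half of the word determines the rest. Equating $k^{2k}$ with $e^{hn/2}$ gives the constant $1/4$.

To build a surface of this genus, we cut $g$ into $M$ pieces of length just under $\log n/(3h)$. We regard them as letters from an alphabet of size $q=o(M^{1/3})$ and apply the second moment method. Let $\cP_M$ be the set of ways to pair the sides of an $M$-gon so as to obtain an oriented surface with all vertices trivalent. Dually, these are one-vertex triangulations. For $\pi,\pi'\in\cP_M$, let $c(\pi,\pi')$ be the number of cycles in the union of the two pairings. The second moment is controlled by the following count.

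\medskip
\noindent{\bf Theorem \ref{thm:pairs}.}
{\it If $1\le q=o(M^{1/3})$, then
$$\sum_{\pi,\pi'\in\cP_M}q^{c(\pi,\pi')}\le e^{o(M)}|\cP_M|^2.$$}

\section{Notation and concepts}

We write $x$ for the point $xo$, and $(x|y)$ for the Gromov product at $o$. Choose $\delta$ so that triangles in $X$ are $\delta$-thin in the tripod sense, and so that $(x|z)\ge\min\{(x|y),(y|z)\}-\delta$ for every base point. Positive constants $C,c$, and those implied by $O$ and $\asymp$, may change from line to line. They depend only on the action unless we say otherwise.

\subsection{Coarse geometry}
We use the following standard facts; see \cite{BH,Coo}.

\smallskip
(G1) We have $|B(r)|\asymp e^{hr}$. Fix a large $C_0$ and put $A(r)=\{x:r-C_0\le|x|\le r+C_0\}$. Then $|A(r)|\asymp e^{hr}$. There are boundedly-to-one maps in both directions between $A(r)\times A(s)$ and $A(r+s)$, such that $z=xuyv$ with $|u|,|v|\le C$ whenever $(x,y)$ and $z$ correspond. One map cuts a geodesic. The other concatenates, inserting $u$ to prevent cancellation and $v$ to adjust the length.

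\smallskip
(G2) Let $\tau(g)=\lim|g^j|/j$. Every $g$ is of the form $ug'u^{-1}$ with $|g'|\le\tau(g)+C$ and $|u|\le(|g|-\tau(g))/2+C$. If $n=\lfloor\tau(g)\rfloor\ge1$, then $g$ has an \emph{axis} of period $n$. This is a map $\gamma:\Z\to G$ with
$$\gamma(t+n)=g\gamma(t),\qquad d(\gamma(s),\gamma(t))=|s-t|\,\tau(g)/n+O(1).$$
We may take $u$ on the axis, so the conjugacy class of $g$ has at most $Cne^{h(r-n)/2}$ elements in $B(r)$. The \emph{increment} of an interval $[s,t]$ is $\gamma(s)^{-1}\gamma(t)$.

\smallskip
(G3) The centralizer of an element of infinite order has at most $C(r+1)$ elements in $B(r)$.

\begin{lem}\label{lem:many}
For large $n$, the set $B(n)\cap[G,G]$ has at least $e^{hn}n^{-C}$ elements and meets at least $e^{hn-C\log^2n}$ conjugacy classes of infinite order.
\end{lem}

\begin{proof}
Some homology class contains at least $e^{hr}r^{-C}$ elements of $A(r)$. For $x,y$ among them, (G1) gives $xuy^{-1}v\in A(2r)$, and then $xuy^{-1}u^{-1}\in B(2r+C)\cap[G,G]$. This map is boundedly-to-one, which proves the first claim. By (G2), only $O(e^{hn-(h/2)\log^2n})$ elements of $B(n)$ have $\tau\le n-\log^2n$, and every other class has at most $e^{C\log^2n}$ elements in $B(n)$.
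\end{proof}

\subsection{Commutator length and quasimorphisms}
It is convenient to extend $\cl$ to all of $G$. Choose $a_1,\dots,a_d\in G$ whose images split $G/[G,G]$ as a direct sum of cyclic groups. Let $\bar g=a_1^{k_1}\cdots a_d^{k_d}$ represent the homology class of $g$, with the exponents of the finite factors reduced modulo their orders. Put $\|g\|=\cl(g\bar g^{-1})$. Then $\|g\|=\cl(g)$ on $[G,G]$, and $|\bar g|\le C(|g|+1)$. Moving one block of a product past another costs one commutator, so
$$\|gg'\|\le\|g\|+\|g'\|+C,\qquad \|g\|\le C(|g|+1).$$

Let $Q$ be the set of functions $\Psi:G\to\mathbb R$ satisfying $\Psi(g^j)=j\Psi(g)$ for $j\in\Z$ and $|\Psi(gg')-\Psi(g)-\Psi(g')|\le1$, and vanishing on those $a_i$ that have infinite order in homology. For $\Psi\in Q$ we have $|\Psi(\bar g)|\le C$ and $|\Psi(g)|\le C(|g|+1)$. Bavard duality \cite{Bav} says that $\scl(g)=\frac12\sup_{\Psi\in Q}\Psi(g)$ on $[G,G]$.

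We also use the topological description of $\scl$ \cite[Section 2.1]{Cal}. If $g\in[G,G]$ has infinite order, then $\scl(g)=\inf-\chi(\Sigma)/2D$. Here $\Sigma$ ranges over compact oriented surfaces in $K(G,1)$, without closed components, whose boundary components represent positive powers of $g$ with exponents adding up to $D$. We may assume that every component has $\chi<0$. Indeed, an annulus can be replaced by a high degree cover with a trivial handle attached.

\subsection{Measures on the boundary}
For $x\in G$ and $\xi\in\partial X$, put $u(x,\xi)=|x|-(x|\xi)$. Up to $O(1)$, this is the distance from $x$ to the ray $[o,\xi)$. Put
$$b(x,\xi)=\liminf_{z\to\xi}\big(d(o,z)-d(x,z)\big)=|x|-2u(x,\xi)+O(1).$$
By Coornaert \cite{Coo} there is a non-atomic probability measure $\mu$ on $\partial X$ with
$$K(x,\xi):=\frac{d(x\mu)}{d\mu}(\xi)\asymp e^{hb(x,\xi)}.$$
It satisfies $\mu\{\xi:(x|\xi)\ge t\}\le Ce^{-ht}$, and the \emph{shadow} $\{\xi:u(x,\xi)\le C\}$ has measure at least $ce^{-h|x|}$. At most $Ce^{hU}$ elements have $r\le|x|\le r+1$ and $u(x,\xi)\le U$. Since $e^{-h|x|}K(x,\xi)\asymp e^{-2hu(x,\xi)}$, we get for $U\ge0$
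\begin{equation}\label{eq:tail}
\sum_{r\le|x|\le r+1,\ u(x,\xi)\ge U}e^{-h|x|}K(x,\xi)\le Ce^{-hU}.
\end{equation}

We take two facts from Bader and Furman \cite{BF}, applied to the quotient of $G$ by the finite kernel of its boundary action. First, there is a symmetric function $\phi(\alpha,\xi)\asymp e^{-2h(\alpha|\xi)}$ such that $\mathfrak m=\phi^{-1}\,\mu\times\mu$ is $G$-invariant. Thus
$$\phi_x(\alpha,\xi):=\phi(x^{-1}\alpha,x^{-1}\xi)=\phi(\alpha,\xi)K(x,\alpha)K(x,\xi).$$
Second, their ergodic theorem, applied to $\phi\in L^1(\mathfrak m)$, gives a constant $\kappa>0$ such that for almost every $(\alpha,\xi)$
\begin{equation}\label{eq:erg}
\lim_{T\to\infty}\frac1T\sum_{x:\ 0\le b(x,\xi)\le T}\phi_x(\alpha,\xi)=\kappa.
\end{equation}

\section{Upper bounds on $N(n,k)$}

\begin{thm}\label{thm:few}
Uniformly in $k\ge1$, we have $\log N(n,k)\le hn/2+2k\log n+o(n)$.
\end{thm}

In a free group, a surface bounding a word gives a pairing of its letters \cite{Cul}. Versions for hyperbolic groups are in \cite{Ol,DF}. Our genus is of order $n/\log n$, so we prove a version whose total error is linear in the genus.

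\begin{defn}
Let $\gamma$ be an axis. Integer intervals $[s,s+w]$ and $[s',s'+w]$ \emph{match} if some $y\in G$ satisfies $d(\gamma(s+t),y\gamma(s'+w-t))\le C_1$ for $0\le t\le w$. Here $C_1$ is a large fixed constant.
\end{defn}

Matching is unaffected by shifting either interval by the period, and it passes to corresponding subintervals. The increments $z,z'$ of matching intervals satisfy $z=az'^{-1}a'$ with $|a|,|a'|\le C_1$.

A \emph{spine} of a surface $\Sigma$ is a trivalent graph in $\Sigma$ whose complement is a collar of $\partial\Sigma$. It has $-3\chi(\Sigma)$ edges. Each edge has two \emph{sides}, and each boundary component runs along a cyclic sequence of sides.

\begin{prop}\label{prop:match}
Let $g$ have an axis of period $n$. Let $\Sigma$ be a compact oriented surface in $K(G,1)$, each of whose components has nonempty boundary and $\chi<0$. Suppose the boundary components represent $g^{d_1},g^{d_2},\dots$ with $d_i\ge1$. Then $\Sigma$ has a spine, with $E$ edges, for which we can assign to each side along the $i$th boundary component an arc of $\Z/d_in$, possibly of length zero, so that:
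\begin{enumerate}
\item the arcs on each circle have disjoint interiors and follow the cyclic order of the sides;
\item the two arcs of each edge match;
\item the gaps between the arcs have total length at most $CE$.
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition \ref{prop:match}}

Call two oriented geodesic segments of length $T$ \emph{opposed} if, for all $t$, the point at time $t$ on the first is within $3\delta$ of the point at time $T-t$ on the second.

\begin{lem}\label{lem:polygon}
Suppose a broken geodesic with vertices $p_0,\dots,p_m$ has no opposed segments of length $T$ in two different sides. Then its length is at most $d(p_0,p_m)+4(T+\delta)m$.
\end{lem}

\begin{proof}
Take Gromov products at $p_0$. Put $a_i=d(p_0,p_i)$ and $b_i=(p_{i-1}|p_i)$. At height $t>0$, keep the indices $i$ with $a_i\ge t$, and join $i-1$ to $i$ when $b_i\ge t$. Call the components \emph{clusters}. The number of clusters has integral $\sum a_i-\sum b_i$, and the length of the path is $\sum(a_{i-1}+a_i-2b_i)$. Hence
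$$\text{length}-a_m=2\int_0^\infty\#\{\text{clusters at height $t$ not containing }m\}\,dt.$$
Define the \emph{excess} of a cluster $[i,j]$ at height $t$ to be $\max\{0,t-(p_i|p_j)\}$.

Let $t$ decrease. Clusters are born as singletons with excess zero. When two clusters merge, the new excess is at most the larger old excess plus $2\delta$. Between these events, the total excess falls at a rate equal to the number of clusters with positive excess. So such clusters contribute at most $2\delta m$ to the integral.

Now suppose $[i,j]$ has excess zero at height $t$, with $j<m$. The points at distance $t$ along $[p_0,p_i]$ and $[p_0,p_j]$ are within $\delta$ of each other. Since $b_i<t$, the first is within $\delta$ of the point of $[p_{i-1},p_i]$ at distance $a_i-t$ from $p_i$. Since $b_{j+1}<t$, the second is within $\delta$ of the point of $[p_j,p_{j+1}]$ at distance $a_j-t$ from $p_j$. As $t$ varies, these last two points trace opposed segments. So the heights at which $[i,j]$ is a cluster of excess zero form an interval of length at most $T$. Any two clusters are nested or disjoint, so there are at most $2m$ of them. They contribute at most $2Tm$.
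\end{proof}

A \emph{labelling} of a spine assigns elements of $G$ to oriented edges, with reversal corresponding to inversion. Consider all labelled spines of $\Sigma$ whose boundary words are conjugate to the given $g^{d_i}$. The map to $K(G,1)$ provides one. Choose one that minimizes the total length $\sum_e|x_e|$ of the labels.

Fix a geodesic $[o,x_e]$ for each edge. A boundary component representing $g^d$ lifts to a bi-infinite broken geodesic made of translates of these, which we may take to be $g^d$-invariant.

\begin{lem}\label{lem:short}
If this boundary component has $m$ sides, of total length $\ell$, then $\ell\le d\tau(g)+Cm$.
\end{lem}

\begin{proof}
We first show that, for a large constant $T$, one period of the path contains no opposed segments of length $T$ in different sides. The period may start in the middle of a side, whose two parts then count as different sides.

We use the following move. Suppose two points of the period are within $3\delta$ of each other in $X$, and lie over distinct points of the spine. Subdivide the spine at both, using nearby orbit points to split the labels. Join the new vertices by an edge through the collar, labelled by the product of the labels between them. This adds $O(1)$ to the total length and cuts off a disc with trivial boundary word. Next delete an edge that has the disc on exactly one side, and suppress vertices of valence two. The result is a labelled spine with the same boundary classes. By minimality, the deleted edge has length $O(1)$.

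Suppose there are opposed segments, the first lying along a side of the edge $e$. If the second does not lie along the other side of $e$, apply the move to their midpoints. The two pieces of $e$ next to the first midpoint have length at least $T/2-C$. On the given side of $e$, exactly one of them borders the disc. On the other side, both do or neither does. So one of them can be deleted, a contradiction.

Suppose instead that the segments lie along the two sides of $e$, and let $x$ be its label. The boundary word contains $z=xsx^{-1}$, where the subword $s$ does not use $e$. Measured along $e$, the segments occupy intervals $[t_0,t_0+T]$ and $[t_0',t_0'+T]$. If $t_0\ne t_0'$, apply the move at $t_0$ and $t_0'$. The piece of $e$ between them has the disc on exactly one side, so $|t_0-t_0'|\le C$.

Let $a(t)\in G$ be near the point of $[o,x]$ at distance $t_0+t$. The two sides lift to a common translate of $[o,x]$ and $z[o,x]$, so $|a(t)^{-1}za(t)|\le C$ for $0\le t\le T$. Fix a large constant $T_1$. If $T$ is large enough, this conjugate takes the same value at two times with $t'\ge t+T_1$. Then $x'=a(t)a(t')^{-1}x$ satisfies $x'sx'^{-1}=z$ and $|x'|\le|x|-T_1+C$. Relabelling $e$ by $x'$ contradicts minimality.

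Lemma \ref{lem:polygon} now gives $d(p,g^dp)\ge\ell-Cm$ for every point $p$ of the path. Let $q_0,q_1,\dots$ be points of the path half a period apart. Then $d(q_i,q_{i+1})\ge\ell/2-Cm$ and $(q_{i-1}|q_{i+1})_{q_i}\le Cm$. If $\ell=O(m)$ we are done. Otherwise the usual local-to-global estimate for chains in a hyperbolic space gives $d(q_0,q_j)\ge j(\ell/2-C'm)$. Let $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:match}]
Put $D=\sum d_i$ and $\lambda=\tau(g)/n\in[1,2)$. By Lemma \ref{lem:short}, $2\sum_e|x_e|\le\lambda Dn+CE$.

Let $p_i$, $i\in\Z$, be the vertices of one lifted boundary path. Choose nearest points $\gamma(t_i)$ to $p_i$ on the axis, equivariantly. Put $s_i=\max_{j\le i}t_j$ and $I_i=[s_{i-1},s_i]$. These intervals tile the corresponding circle in order, and each $I_i$ of positive length lies in $[t_{i-1},t_i]$. So, unless $|I_i|=O(1)$, the path $\gamma(I_i)$ stays within bounded distance of a subsegment of $[p_{i-1},p_i]$ with the same direction and length $\lambda|I_i|-O(1)$.

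Let $I,I'$ be the intervals of the two sides of an edge $e$. Translate their subsegments into $[o,x_e]$, where they run in opposite directions. Their overlap gives matching subintervals of $I$ and $I'$, of some length $w_e\ge0$ with
$$\lambda w_e\ge\lambda(|I|+|I'|)-|x_e|-C.$$
These subintervals are our arcs. Summing over $e$ gives $2\sum w_e\ge Dn-CE$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:few}}

Let $M=12k-6$, and let $\sigma$ be the permutation $i\mapsto i+1$ of $\Z/M$. Formally, $\cP_M$ is the set of fixed-point-free involutions $\pi$ such that every cycle of $\sigma\pi$ has length three. Its elements are the spines of the genus $k$ surface with one boundary component, up to isomorphism, with one side marked. By \cite{WL} (see also \cite{BV}),
\begin{equation}\label{eq:WL}
|\cP_M|=\frac{2\,(6k-3)!}{12^k\,k!\,(3k-2)!}=(12k/e)^{2k}\,k^{O(1)}.
\end{equation}

We count the conjugacy classes with $\cl=k$ and $\lfloor\tau\rfloor=r\ge1$. Apply Proposition \ref{prop:match}, with $E=6k-3$. The class is determined by the increments of the $M$ arcs and $M$ gaps. There are $|\cP_M|$ choices of spine and at most $\binom{r+2M}{2M}$ choices of lengths. The gaps have total length $O(k)$, so their increments can be chosen in at most $C^k$ ways. The increments of one arc from each pair can be chosen in at most $C^ke^{hr/2}$ ways, and those of their partners in at most $C^k$ ways. So the number of classes is at most
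$$C^kk^{2k}\binom{r+24k}{24k}e^{hr/2}.$$
Each has at most $Cre^{h(n-r)/2}$ elements in $B(n)$. By (G2), only $O(e^{hn/2})$ elements of $B(n)$ have $\tau<1$.

We may assume $k\le hn/\log n$, since otherwise the theorem is trivial. Then $C^k$ and the binomial coefficient are $e^{o(n)}$. Summing over $r\le n$ and over all genera up to $k$ finishes the proof. \qed

\section{Surfaces of small genus}

\subsection{Overview}

\begin{thm}\label{thm:main}
For every $\eps>0$ there is $c>0$ such that, for large $n$, all but at most $e^{hn-n^c}$ elements $g\in B(n)\cap[G,G]$ satisfy $|\cl(g)\log n/n-h/4|\le\eps$.
\end{thm}

\begin{thm}\label{thm:growth}
Uniformly in $k\ge1$, $\log N(n,k)=\min\{hn,\ hn/2+2k\log n\}+o(n)$.
\end{thm}

Call a sequence $y_1,\dots,y_M$ in $G$ \emph{cubic} if there is $\pi\in\cP_M$ with $y_{\pi(i)}=y_i^{-1}$ for all $i$. Such a sequence labels a spine, so
$$\cl(y_1\cdots y_M)\le(M+6)/12.$$

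First we show that a sequence of independent letters can be made cubic by changing $o(M)$ of them. The letters have length of order $\log n$, so the changes are not automatically cheap. Next we bound their cost by quasimorphisms, and show that a fixed quasimorphism is almost always small. Finally we cut a random ray into letters that are close enough to independent.

We use McDiarmid's inequality \cite{McD}. Suppose a function of $M$ independent variables changes by at most $a$ when one variable is changed. Then it exceeds its mean by $t$ with probability at most $\exp(-2t^2/a^2M)$, and likewise for the lower tail.

\subsection{Independent letters}

\begin{lem}\label{lem:iid}
Fix $\eta>0$ and let $M\equiv6\pmod{12}$ tend to infinity. Let $x_1,\dots,x_M$ be independent with a symmetric law $\nu$ whose support has size $q=o(M^{1/3})$. With probability at least $1-e^{-\eta^2M}$, they agree in all but $\eta M$ places with a cubic sequence in the support of $\nu$.
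\end{lem}

\begin{proof}
For $\pi\in\cP_M$ put
$$Z_\pi=\prod_{\{i,j\}\in\pi}\frac{\mathbf 1[x_j=x_i^{-1}]}{\nu(x_i)}.$$
By symmetry of $\nu$, this is well defined and $\expect Z_\pi=1$. A cycle of $\pi\cup\pi'$ has $2j$ positions and $2j$ pairs for some $j\ge1$. When $Z_\pi Z_{\pi'}\ne0$, its letters alternate between some $x$ and $x^{-1}$. So the cycle contributes a factor $\sum_x\nu(x)^{2j}/\nu(x)^{2j}=q$ to $\expect Z_\pi Z_{\pi'}$, which therefore equals $q^{c(\pi,\pi')}$. By Cauchy--Schwarz and Theorem \ref{thm:pairs},
$$\prob\Big[\sum_\pi Z_\pi>0\Big]\ge e^{-o(M)}.$$
Let $H$ be the Hamming distance to the set of cubic sequences in the support. McDiarmid's inequality gives $\prob[H=0]\le\exp(-2(\expect H)^2/M)$, so $\expect H=o(M)$. A second application gives the lemma.
\end{proof}

\subsection{The cost of leftover letters}

\begin{prop}\label{prop:round}
If $\ell\ge2$ and $|g|\le\ell$, then
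$$\|g\|\le C\Big(\sup_{\Psi\in Q}|\Psi(g)|+\frac{\ell}{\log\ell}\Big).$$
\end{prop}

\begin{proof}
Let $y=g\bar g^{-1}$ and $n=\lfloor\tau(y)\rfloor\le C\ell$. By Bavard duality it suffices to show that $\cl(y)\le C(\scl(y)+n/\log n)$ for large $n$. (Bounded $n$ accounts for only finitely many conjugacy classes.) Conjugate $y$ so that its axis has $\gamma(0)=1$. Choose a surface as in Proposition \ref{prop:match}, of total degree $D$, with $E/D\le6\scl(y)+1$.

We work in the bar complex, where the triangle $(x,x')$ has boundary $[x]+[x']-[xx']$. Put $R=\lfloor\log n/(20h)\rfloor$, and call a triangle \emph{short} if $x,x'\in B(3R)$. There are $O(n^{0.3})$ short triangles. The \emph{weight} of a $1$-chain $r=\sum r_x[x]$ is $\sum|r_x|(1+|x|)$. The \emph{cost} of a $1$-chain is the infimum of $|\beta|_1+\operatorname{weight}(r)$ over all ways to write it as $\partial\beta+r$, with $\beta$ a real combination of short triangles. Cost is a seminorm.

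Mark an $n$-periodic set of integers that contains $0$ and has gaps between $R/2$ and $R$. For an interval $J$, let $\langle J\rangle$ be the formal sum of the increments of the pieces into which the marks cut $J$. Three estimates follow.
\begin{enumerate}
\item Cutting $J$ at one more point changes $\langle J\rangle$ by a chain of cost $O(1)$.
\item The chain $\langle J\rangle$ has cost $O(1+|J|)$.
\item If $J$ and $J'$ match, then $\langle J\rangle+\langle J'\rangle$ has cost $O(1+|J|/R)$.
\end{enumerate}
For (3), also cut each interval at the points opposite the marks of the other. Corresponding increments satisfy $z=az'^{-1}a'$ with $a,a'$ bounded, so $[z]+[z']$ has cost $O(1)$.

Apply these estimates to the arcs and gaps of Proposition \ref{prop:match}. We find that $D\langle[0,n]\rangle$ has cost $O(E+Dn/R)$. So $\langle[0,n]\rangle$ has cost $O(S)$, where $S=\scl(y)+n/\log n$. Rounding the coefficients of $\beta$ to integers adds only $O(Rn^{0.3})$ and makes $r$ integral. Also $\langle[0,n]\rangle-[y]$ bounds $O(n/R)$ triangles. Thus $[y]=\partial\beta'+r$ over $\Z$, where $|\beta'|_1$ and the weight of $r$ are $O(S)$.

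The chain $r$ is null-homologous. With $O(S)$ triangles we reduce it to a chain of size $O(S)$ on a fixed finite generating set. The null-homologous chains on that set form a lattice. Filling a basis of the lattice once and for all, we fill our chain with $O(S)$ more triangles. So $[y]$ bounds an integral $2$-chain of size $O(S)$. Gluing its triangles along cancelling edges gives an oriented surface of genus $O(S)$ with boundary $y$.
\end{proof}

\subsection{Quasimorphisms are usually small}

\begin{lem}\label{lem:qm}
There is $a>0$ such that, for all $\Psi\in Q$, $r\ge0$ and $0<t\le1$,
$$Z_r(t):=\frac1{|A(r)|}\sum_{x\in A(r)}e^{t\Psi(x)}\le C\exp(Crt^{1+a}).$$
\end{lem}

\begin{proof}
By (G1), $Z_{r+s}(t)\asymp Z_r(t)Z_s(t)$ for $|t|\le1$. Hence $Z_r(t)\asymp e^{r\Lambda(t)}$ for some function $\Lambda$, with constants independent of $\Psi$ and $t$. This function is convex, with $\Lambda(0)=0$ and $\Lambda(1)\le C$. It is even, since $A(r)$ is closed under inversion. So $v(t)=\Lambda(t)/t$ is nonnegative and nondecreasing on $(0,1]$.

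Fix $0<t\le1/2$. Put $\Delta=v(2t)-v(t)$, and take any $r_0$ with $r_0t\Delta\le1$. For $r\le r_0$ and uniform $x\in A(r)$, the variable $Y=\exp(t\Psi(x)-r\Lambda(t))$ has $\expect Y\asymp1$ and $\expect Y^2\asymp e^{2rt\Delta}\asymp1$. By the Paley--Zygmund and Markov inequalities, $Y\asymp1$ with probability at least $c$. So a proportion at least $c$ of $A(r)$ has $\Psi=rv(t)+O(1/t)$. Their inverses have $\Psi=-rv(t)+O(1/t)$.

Using (G1), concatenate elements of the first kind from $A(r)$ with elements of the second kind from $A(r_0-r)$. For every $r\in[0,r_0]$, we find that a proportion at least $c$ of $A(r_0)$ has
$$\Psi=(2r-r_0)v(t)+O(1/t).$$
Only boundedly many of these sets can be pairwise disjoint, so $r_0v(t)\le C/t$. Taking $r_0$ as large as allowed gives $v(t)\le C\Delta$. Thus $v(t)\le(1-c)v(2t)$, and iteration gives $v(t)\le Ct^a$.
\end{proof}

The ball $B(\log n/(3h))$ has $O(n^{1/3})$ elements, and every $\Psi\in Q$ is $O(\log n)$ on it. So for large $n$ there is a set $\cN_n\subset Q$, of size at most $e^{\sqrt n}$, such that each $\Psi\in Q$ is within $1/\log n$ of a member of $\cN_n$ throughout this ball.

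Call $y\in B(2n)$ \emph{$n$-balanced} if $|\Psi(y)|\le n/\log^2n$ for all $\Psi\in\cN_n$. Apply Lemma \ref{lem:qm} to $\pm\Psi$ with $t=n^{-1/4}$. Markov's inequality and a union bound give, for large $n$,
\begin{equation}\label{eq:bal}
\sum_{y\in B(2n)\text{ not $n$-balanced}}e^{-h|y|}\le e^{-\sqrt n}.
\end{equation}
Every $y\in B(2n)$ is a product of $O(n/\log n)$ elements of the small ball. So if $y$ is $n$-balanced, then $\sup_Q|\Psi(y)|=O(n/\log n)$. By Proposition \ref{prop:round},
\begin{equation}\label{eq:crude}
\|y\|\le Cn/\log n\qquad\text{for all $n$-balanced }y.
\end{equation}

\subsection{Cutting a random ray into letters}

In this subsection we fix $0<\eps<1/10$, and constants may depend on $\eps$. Put $W=\{x:(1-\eps)L\le|x|\le L\}$. We need a symmetric law on $W$ for which $\mu$ is almost stationary.

\begin{lem}\label{lem:nu}
For large $L$ there is a symmetric probability measure $\nu$ on $W$, with $\nu(x)\asymp e^{-h|x|}/L$, such that
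$$f(\xi)=\sum_{x:\ u(x,\xi)\le\sqrt L}\nu(x)K(x,\xi)$$
satisfies $f\ge c$, and $\|f-1\|_{L^1(\mu)}\to0$ as $L\to\infty$.
\end{lem}

\begin{proof}
For $x\in W$ put $V_x=\{\alpha:(x|\alpha)\le|x|/3\}$ and $U_x=xV_{x^{-1}}$. Then $\mu(V_x)\to1$ uniformly. Up to a bounded error in the inequality, $U_x$ is the set where $u(x,\xi)\le|x|/3$. Define
$$F(x)=\int_{V_x\times U_x}\phi_x\,d\mu\,d\mu=\int_{V_x\times U_x}\phi\,\phi_x\,d\mathfrak m.$$
Translating by $x^{-1}$ and swapping the coordinates shows that $F(x)=F(x^{-1})$. On $V_x\times U_x$ we have $(\alpha|\xi)=(\alpha|x)+O(1)$, and so
\begin{equation}\label{eq:flat}
\phi(\alpha,\xi)K(x,\alpha)\asymp e^{-h|x|}.
\end{equation}
In particular $F(x)\asymp e^{-h|x|}$.

Let $f_1(\xi)=L^{-1}\sum F(x)K(x,\xi)$, summed over those $x\in W$ with $\xi\in U_x$. Write out
$$F(x)=\int_{V_x\times U_x}\phi(\alpha,\xi')K(x,\alpha)K(x,\xi')\,d\mu(\alpha)\,d\mu(\xi').$$
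Replacing $\phi(\alpha,\xi')$ by $\phi(\alpha,\xi)$ turns $f_1$ into
$$f_2(\xi)=\int\frac1L\sum_{x\in W:\ (\alpha,\xi)\in V_x\times U_x}\mu(V_{x^{-1}})\,\phi_x(\alpha,\xi)\,d\mu(\alpha).$$
By \eqref{eq:flat},
$$\|f_1-f_2\|_1\le C\int\min\{1,|\log\phi(\alpha,\xi)-\log\phi(\alpha,\xi')|\}\,d\Omega,$$
where $\Omega=L^{-1}\sum_{x\in W}e^{-h|x|}\,\mu\times x\mu|_{U_x}\times x\mu|_{U_x}$. By \eqref{eq:tail}, the marginals of $\Omega$ on $(\alpha,\xi)$ and on $(\alpha,\xi')$ are at most $C\,\mu\times\mu$. Moreover $(\xi|\xi')\ge L/2$ holds $\Omega$-almost everywhere. Approximating $\log\phi$ in measure by a continuous function on the compact space $\partial X\times\partial X$, we conclude that $\|f_1-f_2\|_1\to0$.

The integrand defining $f_2$ is bounded, by \eqref{eq:tail} and \eqref{eq:flat}. We claim that it tends to $\eps\kappa$ for almost every $(\alpha,\xi)$. By \eqref{eq:erg}, this is the limit of $L^{-1}\sum\phi_x(\alpha,\xi)$ over those $x$ with $(1-\eps)L<b(x,\xi)\le L$. To compare the two sums, let $l$ be a geodesic from $\alpha$ to $\xi$. Then $\phi_x(\alpha,\xi)\asymp e^{-2hd(x,l)}$. Each sum has $O(Le^{hj})$ terms with $j\le d(x,l)\le j+1$, so the terms with $d(x,l)>j$ contribute $O(e^{-hj})$ after division by $L$. Among the elements with $d(x,l)\le j$, both sums use only those far along $l$ towards $\xi$. For these, $|x|-b(x,\xi)$ is bounded and $(\alpha,\xi)\in V_x\times U_x$. So here the two index sets differ in a number of elements bounded independently of $L$. Letting $L\to\infty$ and then $j\to\infty$ proves the claim.

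Hence $f_1\to\eps\kappa$ in $L^1$. By \eqref{eq:tail}, the same holds if the condition $\xi\in U_x$ is dropped, or is replaced by $u(x,\xi)\le\sqrt L$. Dropping it and integrating gives $L^{-1}\sum_WF\to\eps\kappa$. So $\nu=F/\sum_WF$ has $\|f-1\|_1\to0$. Finally, at least $cL$ elements of $W$ lie within bounded distance of any ray from $o$, so $f\ge c$.
\end{proof}

\begin{prop}\label{prop:weak}
The proportion of $g\in A(n)$ with $\|g\|>(\frac14+2\eps)hn/\log n$ tends to zero.
\end{prop}

\begin{proof}
Put
$$L=\frac{(1-\eps)\log n}{3h},\qquad M_0=\Big\lceil\frac n{(1-2\eps)L}\Big\rceil.$$
Choose $\xi_0$ with law $\mu$. Given the past, choose $x_i$ among the $x\in W$ with $u(x,\xi_{i-1})\le\sqrt L$, with probability $\nu(x)K(x,\xi_{i-1})/f(\xi_{i-1})$. Put $\xi_i=x_i^{-1}\xi_{i-1}$ and $w_i=x_1\cdots x_i$. We take $M_0$ steps, so all $w_i$ lie in $B(2n)$. ``With high probability'' means with probability tending to one as $n\to\infty$.

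\smallskip
\emph{The walk follows the ray.} Suppose $u(w_{i-1},\xi_0)\le2\sqrt L$. After an initial segment of length $O(\sqrt L)$, the ray $[w_{i-1},\xi_0)$ stays within bounded distance of $[o,\xi_0)$. Therefore
\begin{equation}\label{eq:track}
u(w_i,\xi_0)\le u(x_i,\xi_{i-1})+C\le2\sqrt L,
\end{equation}
and by induction this holds for all $i$. Each step increases $b(w_i,\xi_0)$ by between $(1-\eps)L-3\sqrt L$ and $L+C$. So there is an index $M\in[M_0/2,M_0]$, with $M\equiv6\pmod{12}$, such that $w_M$ is within $O(L)$ of the point at distance $n$ along $[o,\xi_0)$.

Fix $y\in G$. Along any trajectory, a step to $y$ is possible at only $O(1)$ times. By \eqref{eq:track}, such a step has probability $O(e^{-2hu(y,\xi_0)}/L)$. Hence
\begin{equation}\label{eq:visits}
\sum_{i\ge1}\prob[w_i=y\mid\xi_0]\le\frac CL\,e^{-h|y|}K(y,\xi_0).
\end{equation}
Together with \eqref{eq:bal}, this shows that with high probability every $w_i$ is $n$-balanced.

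\smallskip
\emph{The letters are nearly independent.} Since $\xi_i=w_i^{-1}\xi_0$, inequality \eqref{eq:visits} also gives
$$\expect\sum_{i=1}^{M_0}|f(\xi_i)-1|\le\frac CL\sum_{y\in B(2n)}e^{-h|y|}\,\|f-1\|_1=o(M_0).$$
As $f\ge c$, with high probability $\prod_{i<j}f(\xi_i)\ge e^{-o(M_0)}$ for all $j\le M_0$. By the chain rule for $K$, the joint law of $x_1,\dots,x_j$ and $\xi_0$ is at most
$$\nu(x_1)\cdots\nu(x_j)\,\frac{K(w_j,\xi_0)\,d\mu(\xi_0)}{f(\xi_0)\cdots f(\xi_{j-1})}.$$
Recall that $\int K(w_j,\cdot)\,d\mu=1$. So, outside a single event of probability $o(1)$, the law of $x_1,\dots,x_j$ is at most $e^{o(M_0)}\nu^{\otimes j}$ for every $j\le M_0$.

Fix $\eta>0$. For $j\in[M_0/2,M_0]$ with $j\equiv6\pmod{12}$, consider two statements.
\begin{enumerate}
\item The sequence $x_1,\dots,x_j$ agrees in all but $\eta j$ places with a cubic sequence in $W$.
\item For all $\Psi\in\cN_n$, we have $|\Psi(w_j)-\sum_{i\le j}\Psi(x_i)|\le\eta j$.
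\end{enumerate}
Under $\nu^{\otimes j}$, each fails with probability at most $e^{-c\eta^2M_0}$ for large $n$. For (1) this is Lemma \ref{lem:iid}, since $|W|=O(n^{(1-\eps)/3})$. For (2), the difference changes by at most $4$ when one letter changes. It has mean zero, because reversing and inverting the sequence changes its sign. Now use McDiarmid's inequality and $|\cN_n|\le e^{\sqrt n}$. It follows that with high probability our walk satisfies (1) and (2) for all these $j$, and in particular for $j=M$.

\smallskip
\emph{Assembling the surface.} By (2), the balance of $w_M$ and the choice of $\cN_n$, we have $|\sum_{i\le M}\Psi(x_i)|\le2\eta M$ for every $\Psi\in Q$. Let $y_1,\dots,y_M$ be the cubic sequence from (1). Put $I=\{i:y_i\ne x_i\}$ and $z=\prod_{i\in I}y_i^{-1}x_i$. The $y_i$ cancel in pairs, so $\sum\Psi(y_i)=0$. Therefore
$$\Psi(z)=\sum_{i\le M}\big(\Psi(x_i)-\Psi(y_i)\big)+O(|I|)=O(\eta M)$$
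for every $\Psi\in Q$. Also $|z|\le4\eta n$. Proposition \ref{prop:round} gives $\|z\|\le C\eta n/\log n$ for large $n$.

Moving the factors of $z$ into place one at a time, we see that $w_M$ differs from $y_1\cdots y_Mz$ by at most $|I|$ commutators. Thus
$$\|w_M\|\le\frac{M_0}{12}+\frac{C\eta n}{\log n}\le\Big(\frac14+\frac32\eps\Big)\frac{hn}{\log n},$$
if $\eta$ is small and $n$ is large.

Every $g\in A(n)$ whose shadow contains $\xi_0$ is within $O(L)$ of $w_M$, and so has $\|g\|\le\|w_M\|+O(L)$. Hence the shadows of the elements in the proposition cover a set of measure $o(1)$. These shadows have bounded overlap, and each has measure at least $ce^{-hn}$. So there are $o(e^{hn})$ such elements.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Theorem \ref{thm:few}, at most $e^{hn-2\eps n+o(n)}$ elements have $\cl(g)\le(h/4-\eps)n/\log n$. For the other direction we amplify Proposition \ref{prop:weak}.

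Fix a small $\theta<1/10$ and put $j=\lfloor n^\theta\rfloor$. We may ignore $B(n/2)$. For an integer $r\in[n/2,n]$, put $m=r/j$. Cutting a geodesic writes each $g\in A(r)$ as $g_1\cdots g_j$ with $g_i\in A(m)$. There are at most $C^je^{hn}$ such tuples.

By \eqref{eq:bal}, the proportion of tuples with an entry that is not $m$-balanced is at most $Cje^{-\sqrt m}$. Call an entry \emph{bad} if $\|g_i\|>(\frac14+2\theta)hm/\log m$. By Proposition \ref{prop:weak}, the proportion of tuples with more than $\theta j$ bad entries is at most $2^jp^{\theta j}$, where $p\to0$. For large $n$, these two kinds of tuple number at most $e^{hn-2j}$ in all. For any other tuple, \eqref{eq:crude} gives
$$\|g\|\le\sum\|g_i\|+Cj\le\Big(\frac h4+C\theta\Big)\frac n{\log m}.$$
Here $C$ is independent of $\theta$, and $\log m=(1-\theta)\log n+O(1)$. Take $\theta$ small and sum over $r$. \qed

\subsection{Proof of Theorem \ref{thm:growth}}

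The upper bound follows from Theorem \ref{thm:few} and (G1). For the lower bound, note that by (G3) an element of infinite order in $B(m)$, $m\le n$, has at least $ce^{h(n-m)/2}/n$ conjugates in $B(n)$.

Fix a small $\eps>0$. If $k\le\eps n/\log n$, the conjugates of one commutator of infinite order give $\log N(n,k)\ge hn/2-o(n)$. Otherwise put $m=\min\{n,\ 4(1-\eps)k\log n/h\}$. By Lemma \ref{lem:many} and Theorem \ref{thm:main}, $B(m)$ meets $e^{hm-o(n)}$ classes of infinite order with $\cl\le k$. Hence $\log N(n,k)\ge hn/2+hm/2-o(n)$. In both cases this is within $O(\eps n)$ of the upper bound. \qed

\section{Counting pairs of triangulated surfaces}

It remains to prove the estimate used in Lemma \ref{lem:iid}.

\begin{thm}\label{thm:pairs}
Let $q\ge1$ and $\theta=\lceil q(2M)^{2/3}\rceil$. Then
$$\sum_{\pi,\pi'\in\cP_M}q^{c(\pi,\pi')}\le e^{O(\sqrt M)}\binom{M+\theta}{M}|\cP_M|^2.$$
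In particular, the sum is at most $e^{o(M)}|\cP_M|^2$ if $q=o(M^{1/3})$.
\end{thm}

The exponent $1/3$ cannot be raised. Over an alphabet of size $q$, at most $|\cP_M|q^{M/2}$ of the $q^M$ sequences are cubic, and $|\cP_M|=M^{M/6}e^{O(M)}$.

Let $\mathcal C_2$ and $\mathcal C_3$ be the conjugacy classes in $S_M$ whose cycles all have length two and three, respectively. We first do the count for arbitrary pairings, with no condition on the vertices.

\begin{lem}\label{lem:story}
For $\pi\in\mathcal C_2$ and an integer $\theta\ge1$, the average of $\theta^{c(\pi,\pi')}$ over $\pi'\in\mathcal C_2$ is at most $\binom{M+\theta}M$.
\end{lem}

\begin{proof}
Build $\pi'$ one pair at a time. When $2j+2$ positions remain, the first of them has $2j+1$ possible partners, and exactly one of these closes a cycle of $\pi\cup\pi'$. So the average is
$$\prod_{j=0}^{M/2-1}\frac{\theta+2j}{1+2j}\le\prod_{i=0}^{M-1}\frac{\theta+i}{1+i}\le\binom{M+\theta}M.\qedhere$$
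\end{proof}

Next we show that asking both pairings to be trivalent changes the weight of each cycle by a factor of at most $(2M)^{2/3}$.

\begin{lem}\label{lem:char}
If $\omega\in S_M$ has $2c$ cycles, counting fixed points, then the number of pairs $\rho,\rho'\in\mathcal C_3$ with $\rho^{-1}\rho'=\omega$ is at most
$$e^{O(\sqrt M)}\,(2M)^{2c/3}\,|\mathcal C_3|^2/M!.$$
\end{lem}

\begin{proof}
By the formula of Frobenius, the number is
$$\frac{|\mathcal C_3|^2}{M!}\sum_\chi\frac{\chi(\rho)^2\chi(\omega)}{\chi(1)},$$
where $\rho$ is any element of $\mathcal C_3$ and $\chi$ runs over the $e^{O(\sqrt M)}$ irreducible characters. Fomin and Lulov \cite{FL} proved that
$$|\chi(\rho)|\le\frac{(M/3)!\,3^{M/3}}{(M!)^{1/3}}\,\chi(1)^{1/3}=O(M^{1/3})\,\chi(1)^{1/3}.$$
Since $|\chi(\omega)|\le\chi(1)$, each term of the sum is at most $O(M^{2/3})|\chi(\omega)|^{2/3}$.

In a Young diagram, the cells with a given hook length lie in distinct rows and distinct columns. If there are $t$ of them, their rows contain at least $1+2+\dots+t$ cells. So a diagram with at most $M$ cells has at most $\sqrt{2M}$ rim hooks of any given length. The Murnaghan--Nakayama rule now gives $|\chi(\omega)|\le(\sqrt{2M})^{2c}=(2M)^c$, and the lemma follows.
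\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pairs}]
For any $\sigma\in S_M$, let $S(\sigma)$ be the sum of $q^{c(\pi,\pi')}$ over those $\pi,\pi'\in\mathcal C_2$ with $\sigma\pi,\sigma\pi'\in\mathcal C_3$. The sum $S$ in the theorem is the common value of $S(\sigma)$ on the $(M-1)!$ cycles of length $M$. Hence
$$(M-1)!\,S\le\sum_{\pi,\pi'\in\mathcal C_2}q^{c(\pi,\pi')}\,\#\{\sigma:\sigma\pi,\sigma\pi'\in\mathcal C_3\}.$$
Putting $\rho=\sigma\pi$ and $\rho'=\sigma\pi'$ identifies these $\sigma$ with the solutions of $\rho^{-1}\rho'=\pi\pi'$ in $\mathcal C_3$. Each cycle of $\pi\cup\pi'$ gives two cycles of the permutation $\pi\pi'$. So Lemmas \ref{lem:char} and \ref{lem:story} give
$$S\le e^{O(\sqrt M)}\binom{M+\theta}M\Big(\frac{|\mathcal C_2|\,|\mathcal C_3|}{M!}\Big)^2.$$
With $M=12k-6$, Stirling's formula gives
$$\frac{|\mathcal C_2|\,|\mathcal C_3|}{M!}=\frac{M!}{2^{M/2}(M/2)!\;3^{M/3}(M/3)!}=(12k/e)^{2k}\,k^{O(1)}.$$
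By \eqref{eq:WL}, this agrees with $|\cP_M|$ up to a power of $M$.
\end{proof}

\section{Comments}

\subsection{Random words and random geodesics}

In a free group, a polynomial fraction of the reduced words of even length $n$ lie in the commutator subgroup \cite{Sh}. So Theorem \ref{thm:main} and \eqref{eq:CW} give the following.

\begin{cor}
Let $g$ be a uniformly random reduced word of even length $n$ in the commutator subgroup of a free group of rank $r\ge2$. Then, in probability,
$$\cl(g)\,\frac{\log n}n\to\frac{\log(2r-1)}4\qquad\text{and}\qquad\frac{\cl(g)}{\scl(g)}\to\frac32.$$
\end{cor}

In a closed negatively curved manifold, closed geodesics correspond to nontrivial conjugacy classes, and their length is $\tau$. By (G2), those of length at most $n$ have representatives in $B(n+C)$. By Lemma \ref{lem:many}, the null-homologous ones far outnumber the exceptions in Theorem \ref{thm:main}.

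\begin{cor}
In a closed negatively curved manifold with volume entropy $h$, choose a null-homologous closed geodesic of length at most $n$ uniformly at random. With probability tending to one, the least genus of a singular oriented surface that it bounds is $(\frac14+o(1))hn/\log n$. For a hyperbolic $d$-manifold, $h=d-1$.
\end{cor}

\subsection{Comparison with earlier work}

Calegari and Walker \cite{CW} build surfaces from tripods whose legs have length about $\log n/(2h)$. They use all available tripods at once, so the boundary winds many times around the word. Theorem \ref{thm:few} shows that such long legs cannot be assembled into a surface of degree one. The right length in degree one is $\log n/(3h)$, which accounts for the ratio $3/2$. The bound \eqref{eq:crude} is a form of the upper bound of Calegari and Maher \cite{CM}, who prove it for word metrics by pairing subwords.

The proof of Theorem \ref{thm:few} follows the strategy of \cite{DGK}. For free groups it needs only Culler's normal form \cite{Cul} and the count \eqref{eq:WL}. The one-edge-at-a-time count in Lemma \ref{lem:story} is the simplest case of the gluing process used in \cite{BM,DGK}. Gamburd \cite{Gam} applied the Fomin--Lulov bound to a single random gluing of triangles, whereas Theorem \ref{thm:pairs} concerns two gluings of the same polygon. The device of boosting a weak second moment bound by concentration is due to Frieze \cite{Fr}. Connell and Muchnik \cite{CoM} constructed random walks for which Patterson--Sullivan measures are exactly stationary. Lemma \ref{lem:nu} gives only approximate stationarity, but its walk is symmetric, as the pairing of letters requires.

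\subsection{Powers}

For a typical word in a free group, $\cl(g^j)/j$ passes from about $hn/(4\log n)$ at $j=1$ to about $hn/(6\log n)$ as $j\to\infty$. If the $j$ copies of $g$ imposed independent constraints, counting surfaces would suggest
$$\frac{\cl(g^j)}j\approx\frac{hn}{4\log(n\min\{j,\sqrt n\})}.$$
The stable value would then be reached near $j=\sqrt n$. This is only a heuristic, and we leave it as a question.

\begin{thebibliography}{99}

\bibitem{BV} R. Bacher and A. Vdovina, Counting 1-vertex triangulations of oriented surfaces, \emph{Discrete Math.} 246 (2002).

\bibitem{BF} U. Bader and A. Furman, Some ergodic properties of metrics on hyperbolic groups, arXiv:1707.02020.

\bibitem{Bav} C. Bavard, Longueur stable des commutateurs, \emph{Enseign. Math.} 37 (1991).

\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BM} R. Brooks and E. Makover, Random construction of Riemann surfaces, \emph{J. Differential Geom.} 68 (2004).

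\bibitem{Cal} D. Calegari, \emph{scl}, MSJ Memoirs 20, 2009.

\bibitem{CM} D. Calegari and J. Maher, Statistics and compression of scl, \emph{Ergodic Theory Dynam. Systems} 35 (2015).

\bibitem{CW} D. Calegari and A. Walker, Random rigidity in the free group, \emph{Geom. Topol.} 17 (2013).

\bibitem{CCN} R. Chakraborty, I. Choi and B. Nag, Counting elements and conjugacy classes of fixed genus in hyperbolic groups, arXiv:2611.25330.

\bibitem{CoM} C. Connell and R. Muchnik, Harmonicity of quasiconformal measures and Poisson boundaries of hyperbolic spaces, \emph{Geom. Funct. Anal.} 17 (2007).

\bibitem{Coo} M. Coornaert, Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov, \emph{Pacific J. Math.} 159 (1993).

\bibitem{Cul} M. Culler, Using surfaces to solve equations in free groups, \emph{Topology} 20 (1981).

\bibitem{DGK} D. Dotterrer, L. Guth and M. Kahle, 2-complexes with large 2-girth, \emph{Discrete Comput. Geom.} 59 (2018).

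\bibitem{DF} A. Duncan and S. Fulthorp, Orientable and non-orientable genus $n$ Wicks forms over hyperbolic groups, arXiv:1509.01308.

\bibitem{ES} V. Erlandsson and J. Souto, Counting geodesics of given commutator length, \emph{Forum Math. Sigma} 11 (2023).

\bibitem{FL} S. Fomin and N. Lulov, On the number of rim hook tableaux, \emph{J. Math. Sci.} 87 (1997).

\bibitem{Fr} A. Frieze, On the independence number of random graphs, \emph{Discrete Math.} 81 (1990).

\bibitem{Gam} A. Gamburd, Poisson--Dirichlet distribution for random Belyi surfaces, \emph{Ann. Probab.} 34 (2006).

\bibitem{McD} C. McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics}, Cambridge Univ. Press, 1989.

\bibitem{Ol} A. Yu. Ol'shanskii, Diagrams of homomorphisms of surface groups, \emph{Siberian Math. J.} 30 (1989).

\bibitem{Park} P. S. Park, Conjugacy growth of commutators, arXiv:1802.09507.

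\bibitem{Sh} R. Sharp, Local limit theorems for free groups, \emph{Math. Ann.} 321 (2001).

\bibitem{WL} T. Walsh and A. Lehman, Counting rooted maps by genus I, \emph{J. Combin. Theory Ser. B} 13 (1972).

\end{thebibliography}

\end{document}
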